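\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{thm}[defin]{Theorem}
\newtheorem{lem}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{quest}[defin]{Question}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\newtheorem*{keyobs}{Key Observation}
\newtheorem*{organ}{Organization}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\M}{\mathcal M}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fB}{\mathfrak B}
\newcommand{\KR}{\mathcal{KR}_{GH}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\hgt}{ht}
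\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\title[Projective moduli of K\"ahler--Ricci solitons]{The projective moduli space of Fano varieties with K\"ahler--Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that log Fano pairs with K\"ahler--Ricci solitons and a fixed Hilbert character are parametrized by a projective scheme. It follows that Inoue's analytic moduli space of Fano manifolds with solitons is quasi-projective, and that its Gromov--Hausdorff compactification is projective. The construction works for weighted K-stability with any positive continuous weight. We trade the weight for a family of boundary divisors, to which ordinary K-moduli theory applies.
\end{abstract}

\maketitle
\tableofcontents

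\section{Introduction}

The purpose of this paper is to give the moduli space of K\"ahler--Ricci solitons the same algebraic structure as the moduli space of K\"ahler--Einstein Fano varieties. We first recall what is known about the two spaces.

The moduli space of smoothable K\"ahler--Einstein Fano varieties was first built with the help of Gromov--Hausdorff limits (see \cite{LWX}). The theory has since become algebraic. K-semistable log Fano pairs with fixed numerical invariants form a stack of finite type, which has a projective good moduli space with ample CM line bundle \cite{BX, ABHLX, BLX, BHLX, CP, XZ, LXZ}. We refer to this as the K-moduli theorem.

For solitons, Inoue \cite{Ino} put a canonical complex analytic structure on the space $\KR(n)$ of $n$-dimensional Fano manifolds with K\"ahler--Ricci solitons. The idea there is to deform a manifold together with the action of the torus $T$ generated by its soliton vector field. The method needs smoothness, and it gives openness only in the real topology, because the modified Futaki invariant is irrational. Questions 5.7--5.9 of \cite{Ino} ask whether this space is quasi-projective, whether the compactification $\overline{\KR}(n)$ of Phong--Song--Sturm \cite{PSS} is projective, and whether singular Fano varieties with solitons have a moduli space.

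Han--Li \cite{HL1, HL2} and Blum--Liu--Xu--Zhuang \cite{BLXZ1} later proved that a log Fano pair carries a soliton exactly when it is K-polystable in the modified sense, and that every log Fano pair degenerates canonically to such a pair. The paper \cite{BLXZ1} also constructs a finite type stack of pairs with bounded $h$-invariant. It announces a proper good moduli space for solitons as future work; we know of no proof in print. Miao--Wang \cite{MW} described explicit families of solitons with non-trivial moduli. In the parallel setting of Fano cones, Odaka \cite{Oda} constructed proper moduli spaces and left their projectivity as a conjecture.

Solitons correspond to the weight $g(x)=e^{\langle x,\xi\rangle}$ on the moment polytope $P$. We allow an arbitrary weight. The definitions are given in section 2.

\begin{mainthm}[Theorem \ref{good} + Theorem \ref{main}]
Fix a positive integer $q$, a torus $T$, a Hilbert character $\chi$ and a continuous function $g:P\to\R_{>0}$. Let $\fM_{\chi,g}$ be the stack of $g$-K-semistable log Fano $T$-pairs $(X,\Delta)$ over $\C$ with character $\chi$ and with $q\Delta$ integral. Then $\fM_{\chi,g}$ is an Artin stack of finite type. It has a good moduli space $\M_{\chi,g}$, whose closed points correspond to the $g$-K-polystable pairs. This space is a projective scheme, and the weighted CM $\R$-line bundle on it is ample.
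\end{mainthm}

This answers the three questions above.

\begin{maincor}[Theorem \ref{soliton}]
Log Fano pairs with K\"ahler--Ricci solitons, with fixed $q$ and fixed K-optimal character, form a projective moduli scheme. The complex space $\KR(n)$ is the analytification of a quasi-projective scheme. Its compactification $\overline{\KR}(n)$ is homeomorphic to a projective scheme containing $\KR(n)$ as a dense Zariski open subset.
\end{maincor}

Our main tool reduces weighted stability to ordinary stability. We write $g=\theta+(g-\theta)$ for a small constant $\theta>0$. The second summand is replaced by a boundary divisor $D$, built from a basis of $H^0(X,-m(K_X+\Delta))$ with rational coefficients approximating $g-\theta$.

\begin{keyobs}[Lemma \ref{key}]
Every $g$-K-semistable pair has a $g$-K-semistable degeneration $(X,\Delta)$, with an action of a possibly larger torus, such that for large $m$ all the pairs $(X,\Delta+D)$ are K-semistable in the ordinary sense.
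\end{keyobs}

We obtain properness by minimizing the CM degree of $(X,\Delta+D)$ over all choices of $D$. The K-moduli theorem is thus an input, and we do not reprove it. We need no weighted version of the finite generation theorem of \cite{LXZ}, and no $\Theta$-stratification for the weight $g$.

Several ideas are borrowed. Weighted basis divisors come from \cite{RTZ, BLXZ1}. Section 3 follows the strategy of \cite{BX, ABHLX}. Lemma \ref{key} is modelled on wall-crossing arguments such as those of \cite{ADL}. The last step in the proof of properness is a Langton type modification, as in \cite{AHLH, BHLX}; a different proof of unweighted properness by minimization is in \cite{BLXZ2}. The proof of ampleness adapts the use of Harder--Narasimhan filtrations and twists in \cite{CP, XZ}, together with Koll\'ar's ampleness lemma \cite{Kol1}.

\begin{organ}
In section 2, we review weighted K-stability, introduce basis divisors, and show that finitely many types of test configurations detect instability. This gives Zariski openness. In section 3, we construct a separated good moduli space. In section 4, we prove properness and projectivity, and we compare our space with the spaces of \cite{Ino, PSS}. Section 5 contains remarks and questions.
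\end{organ}

\section{Weighted K-stability}

We work over $\C$. The statements about a single pair hold over any algebraically closed extension of $\C$, and we apply them to geometric fibres.

\subsection{Weights}

Let $T$ be a torus with character lattice $\mathsf M$ and cocharacter lattice $\mathsf N$. A \emph{log Fano $T$-pair} is a projective klt pair $(X,\Delta)$ of dimension $n$ with $L:=-(K_X+\Delta)$ ample, together with an action of $T$. The action need not be effective. We often write $X$ for the pair. The action lifts canonically to $L$, so
\[ V_m:=H^0(X,mL)=\bigoplus_{\alpha\in\mathsf M}V_{m,\alpha}. \]
The degree $m$ is always sufficiently divisible. Put $N_m=\dim V_m$ and $N_{m,\alpha}=\dim V_{m,\alpha}$. The \emph{Hilbert character} $\chi$ is the collection of the $N_{m,\alpha}$, considered in sufficiently divisible degrees. The measures $N_m^{-1}\sum N_{m,\alpha}\delta_{\alpha/m}$ converge to the Duistermaat--Heckman probability measure $\mu$. Its support is the moment polytope $P$, and its barycentre is rational.

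Unless we say otherwise, valuations are divisorial and $T$-invariant, bases of $V_m$ consist of $T$-eigenvectors, and test configurations are $T$-equivariant. We write $A(v)$ for the log discrepancy of $v$, and $\tau(v)=\sup v(\sigma)/m$, taken over all $m$ and all $0\ne\sigma\in V_m$.

\begin{lem}\label{okounkov}
Let $\psi\ge0$ be continuous on $P$. Let $\F$ be a $T$-invariant, multiplicative, linearly bounded filtration of $\bigoplus V_m$, with jumping numbers $a_{\alpha,i}$ on $V_{m,\alpha}$. Then the limit
\[ S_\psi(\F):=\lim_{m\to\infty}\frac1{mN_m}\sum_{\alpha,i}\psi(\alpha/m)\,a_{\alpha,i} \]
exists. For the filtration of a valuation $v$, the $m$-th term is at most $S_\psi(v)+\e_m\tau(v)$, where $\e_m\to0$ is independent of $v$.
\end{lem}

\begin{proof}
Take a fixed point on an equivariant resolution, and semi-invariant local coordinates at this point. The lexicographic valuation $\nu$ defines an Okounkov body $O\subset\R^n$. There is an affine map $p$ with $p(\nu(\sigma)/m)=\alpha/m$ for all $0\neq\sigma\in V_{m,\alpha}$. Hence $\mu$ is the image under $p$ of the normalized Lebesgue measure of $O$.

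Choose a basis $\sigma_i$ compatible with $\F$ such that the points $y_i=\nu(\sigma_i)/m$ are distinct. Let $\varphi$ be the concave transform of $\F$. By \cite{BC}, we have $a_i/m\le\varphi(y_i)$, and the points $(y_i,a_i/m)$ equidistribute on the graph of $\varphi$. So the limit is the average of $(\psi\circ p)\varphi$ over $O$.

For a valuation, $0\le\varphi\le\tau(v)$. Concave functions $O\to[0,1]$ are equi-Lipschitz on compact subsets of the interior, and $\partial O$ has measure zero. Hence the sums $N_m^{-1}\sum\psi(p(y_i))\varphi(y_i)/\tau(v)$ converge uniformly in $v$.
\end{proof}

Put $S=S_1$. Fix a continuous $g:P\to\R_{>0}$, normalized by $\int g\,d\mu=1$, and put $\beta_g=A-S_g$.

A non-trivial special test configuration with central fibre $X_0$ corresponds to a valuation $v$, which we call \emph{special}. We have $V_m(X_0)=\gr_vV_m$, and we fix signs so that $\Gm$ acts on $\gr_v^aV_m$ with weight $a-mA(v)$. Writing $\mathrm{wt}$ for the total weight, we get
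\begin{equation}\label{futaki}
\beta_g(v)=-\lim_{m\to\infty}\frac1{mN_m}\sum_\alpha g(\alpha/m)\,\mathrm{wt}\,V_{m,\alpha}(X_0).
\end{equation}
For $g$ proportional to $e^{\langle x,\xi\rangle}$, this is the modified Futaki invariant of \cite{Ino}, up to a positive factor.

\begin{defin}
The pair $X$ is \emph{$g$-K-semistable} if $\beta_g(v)\ge0$ for every valuation $v$. It is \emph{$g$-K-polystable} if, in addition, every special test configuration with $\beta_g=0$ is a product.
\end{defin}

Lemma \ref{test} below shows that it is enough to test special valuations. We write \emph{semistable} and \emph{unstable} for the weighted notions, and we keep \emph{K-semistable} for the ordinary one.

A one parameter subgroup and its inverse give product test configurations with opposite values of \eqref{futaki}. So $\beta_g=0$ for every special test configuration with semistable central fibre. For the same reason, semistable pairs exist only if
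\begin{equation}\label{bary}
\int_P x\,g(x)\,d\mu=0.
\end{equation}
We assume \eqref{bary}. Then $0$ lies in the relative interior of $P$.

\subsection{Known results}

Families of pairs are understood as in \cite[Chapter 7]{Xu}. Over a normal base, they are the usual $\Q$-Gorenstein families. Let $\delta=\inf A/S$, taken over all divisorial valuations, invariant or not. We use the following results. Items (K1)--(K4) are also proved in \cite{Xu}.

\begin{enumerate}
\item[(K1)] We have $S\le\tau\le(n+1)S$, and a log Fano pair is K-semistable if and only if $\delta\ge1$ (see \cite{BJ}).

\item[(K2)] Suppose $\delta<1$. Then $\delta$ is computed by a divisorial valuation, which can be chosen invariant under any given torus acting on the pair. Every divisorial valuation computing $\delta$ is special, and its central fibre has the same $\delta$ \cite{LXZ, BLZ, BHLX}. In particular, $\min(\delta,1)$ can be tested on invariant valuations.

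\item[(K3)] The function $\min(\delta,1)$ is constructible and lower semicontinuous in families \cite{BLX}. Fix $n$, $q$, the volume and $0<c\le1$. The pairs with $\delta\ge c$ form a stack of finite type, which is the quotient of a separated scheme of pluri-anticanonically embedded pairs.

\item[(K4)] For $c=1$ this stack is $\Theta$-reductive and has a projective good moduli space, on which the CM line bundle is ample. The CM line bundle is a negative multiple of the leading Knudsen--Mumford coefficient of $\det f_*\mathcal O(mL)$ \cite{ABHLX, XZ, LXZ}.

\item[(K5)] Let $f:(\X,B)\to C$ be a normal projective pair over a smooth projective curve, with $B\geq 0$ and with a klt fibre. If $K_{\X/C}+B$ is $f$-ample, then it is nef \cite{Fuj}. If $J$ is Cartier and $J-K_{\X/C}-B$ is nef and $f$-ample, then $f_*\mathcal O(J)$ is nef \cite[Proposition 6.3]{CP}.

\item[(K6)] A stack of finite type with affine diagonal has a separated good moduli space if it is $\Theta$-reductive and S-complete for DVRs essentially of finite type. This space is proper if and only if the stack satisfies the existence part of the valuative criterion, with finite extensions allowed \cite{AHLH}.

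\item[(K7)] Let $\Lambda$ be an $\R$-line bundle on a proper algebraic space. Suppose $\Lambda^{\dim W}\cdot W>0$ for all integral closed subspaces $W$ of positive dimension. Then $\Lambda$ is a positive real combination of ample line bundles, and the space is a projective scheme \cite[Theorem 1.6]{FM}.
\end{enumerate}

\subsection{Basis divisors}

Fix a rational number $0<\theta<\min g$. Since $S_g\ge\theta S$, semistable pairs have $\delta\ge\theta$.

For $\vartheta\in\{0,\theta\}$ and large $m$, choose positive rational numbers $w_{m,\alpha}$, depending on $\vartheta$, such that $mN_mw_{m,\alpha}-(g(\alpha/m)-\vartheta)\to0$ uniformly and
\begin{equation}\label{balance}
\sum_\alpha m\,w_{m,\alpha}N_{m,\alpha}=1-\vartheta,\qquad
\vartheta\int x\,d\mu+\sum_\alpha w_{m,\alpha}N_{m,\alpha}\,\alpha=0 .
\end{equation}
Such numbers exist. The naive choice satisfies \eqref{balance} in the limit, by \eqref{bary}. The $L^2(\mu)$ pairing is nondegenerate on affine functions on $P$, so adding a small affine function to $g$ removes the error. Finally, the equations are rational, so their rational solutions are dense. The second equation is used only in Lemma \ref{key}; the lemmas of this subsection do not need \eqref{bary}.

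An \emph{$(m,\vartheta)$-divisor} is a divisor
\[ D_\sigma=\sum_{\alpha,i}w_{m,\alpha}\dv(\sigma_{\alpha,i})\sim_\Q(1-\vartheta)L, \]
where $\sigma=(\sigma_{\alpha,i})$ is a basis of $V_m$. Put
\[ S^m_\vartheta(v)=\vartheta S(v)+\max_\sigma v(D_\sigma). \]
Every basis compatible with $v$ attains the maximum. By Lemma \ref{okounkov} and (K1), there are positive rational numbers $\e_m\to0$, depending on $X$ but not on $v$, such that
\begin{equation}\label{approx}
S^m_\vartheta(v)\to S_g(v),\qquad S^m_\vartheta(v)\le(1+\e_m)S_g(v).
\end{equation}
We repeatedly use that two filtrations of a vector space have a common compatible basis.

\begin{lem}\label{basis}
\begin{enumerate}
\item If $X$ is semistable, then $(X,\Delta+(1-\e_m)D)$ is klt for every $(m,0)$-divisor $D$.
\item Suppose a torus $T'\supset T$ acts on $X$, and let $g'$ be the pull-back of $g$. Then $X$ is semistable for $(T,g)$ if and only if it is semistable for $(T',g')$.
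\end{enumerate}
\end{lem}

\begin{proof}
The klt property of an invariant pair can be tested on invariant valuations, so (1) follows from \eqref{approx}.

In (2), we have $S_g=S_{g'}$ on $T'$-invariant valuations. This gives one direction. For the other, let $v$ be $T$-invariant. Choose a basis compatible with $v$ and with the weight filtration of a generic one parameter subgroup of $T'$. Under this subgroup, its $(m,0)$-divisor $D$ degenerates to the divisor $D_0$ of a $T'$-eigenbasis. The pair $(X,\Delta+(1-\e_m)D_0)$ is klt by \eqref{approx} for $T'$. Hence so is $(X,\Delta+(1-\e_m)D)$. Thus $A(v)\ge(1-\e_m)S^m_0(v)$, and we let $m\to\infty$.
\end{proof}

\begin{lem}\label{test}
Suppose $X$ is unstable and $\delta(X)\ge c$, where $0<c\le1$. Then there is a special valuation $v$ with $\beta_g(v)<0$ whose central fibre has $\delta\ge c':=\theta c/(2n+2)$.
\end{lem}

\begin{proof}
By \eqref{approx}, we can fix $\rho<1$ and $m$ such that
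\[ t_0:=\inf_v A(v)/S^m_\theta(v)<\rho,\qquad \rho S^m_\theta\le S_g. \]
Since $S^m_\theta\le\tau\le(n+1)S$, we have $t_0\ge c/(n+1)$. Take a rational $t\in(t_0,\rho)$ with $(t-t_0)(n+1)\le t_0\theta/2$. For every $(m,\theta)$-divisor $D$ and every valuation $v$,
\[ A(v)-t\,v(D)\ge(t_0-t)S^m_\theta(v)+t\theta S(v)\ge\tfrac12t_0\theta S(v)\ge c'S(v). \]
So $(X,\Delta+tD)$ is log Fano. Its anticanonical class is $\kappa L$, where $\kappa=1-t+t\theta$.

As $t>t_0$, some $D$ and $v$ satisfy $A(v)-t\,v(D)<t\theta S(v)$. For this $D$, the number $\delta_D=\delta(X,\Delta+tD)$ is less than $1$, and $c'\le\kappa\delta_D<t\theta$. Let $v$ be an invariant valuation computing $\delta_D$, as in (K2). It is special for $(X,\Delta+tD)$, hence also for $(X,\Delta)$, because $D$ is proportional to $L$. We have
\[ A(v)<t\,v(D)+t\theta S(v)\le tS^m_\theta(v)\le S_g(v). \]
On the central fibre, (K2) gives $A_{X_0,\Delta_0}\ge A_{X_0,\Delta_0+tD_0}\ge\kappa\delta_DS\ge c'S$.
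\end{proof}

\subsection{The moduli stack}

Let $\fB$ be the stack of log Fano $T$-pairs with character $\chi$, with $q\Delta$ integral and with $\delta\ge\theta^2/(4n+4)$. Let $\fB^\circ\subset\fB$ be the open substack where $\delta\ge\theta/2$.

By (K3), there is an $r$ such that $rL$ is very ample on all members of $\fB$, and their characters agree in all degrees divisible by $r$. From now on $r$ divides $m$. Adding a basis of each $V_{r,\alpha}$ to the data gives
\[ \fB=[Z/G],\qquad G=\prod_\alpha GL(N_{r,\alpha}), \]
where $Z$ is a separated scheme of finite type. In particular $\fB$ has affine diagonal. For a family $f$ in $\fB$, the sheaf $\E_m=f_*\mathcal O(mL)=\bigoplus\E_{m,\alpha}$ is locally free and commutes with base change.

\begin{lem}\label{finite}
The unstable locus of $\fB^\circ$ is constructible. There are $\gamma>0$ and $m_0$ such that every unstable $X\in\fB^\circ$ has a special valuation $v$, with central fibre in $\fB$, which satisfies
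\[ A(v)\le(1-\gamma)S^m_\theta(v)\qquad\text{for all }m\ge m_0. \]
\end{lem}

\begin{proof}
A special test configuration with central fibre in $\fB$ is given by a point $z\in Z$ and a cocharacter $\eta$ of the diagonal torus $T_G\subset G$ such that $\lim_{t\to0}\eta(t)z$ exists in $Z$.

By Sumihiro's theorem, the normalization of $Z$ is covered by finitely many $T_G$-invariant affine open sets. Embed each of them into a representation. The weights that occur cut the cocharacter space into finitely many relatively open rational cones $\mathfrak c$. For a given $z$, the existence and the value of the limit depend only on the cone containing $\eta$. The limit is therefore fixed by the subtorus $T_{\mathfrak c}$ spanned by this cone.

On a connected component $Y$ of $Z^{T_{\mathfrak c}}$, the $T\times T_{\mathfrak c}$-characters of the spaces $V_m$ are constant. By \eqref{futaki}, $\beta_g$ is then a linear function of $\eta$ that depends only on $(\mathfrak c,Y)$. Whenever this function takes a negative value on $\mathfrak c$, choose one integral $\eta_{\mathfrak c,Y}\in\mathfrak c$ at which it is negative.

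By Lemma \ref{test}, a member of $\fB^\circ$ is unstable if and only if, for one of these finitely many choices, it is represented by a point $z$ with $\lim\eta_{\mathfrak c,Y}(t)z\in Y$. This condition is constructible.

The numbers $A(v)$ and $S^m_\theta(v)$ of the resulting valuation depend only on the $T\times\Gm$-character of the central fibre, since $-mA(v)$ is the least weight in large divisible degree $m$. Only finitely many characters occur, and for each of them $\lim_m S^m_\theta(v)>A(v)$. This gives $\gamma$ and $m_0$.
\end{proof}

\begin{prop}\label{open}
The semistable pairs form an open substack $\fM=\fM_{\chi,g}$ of $\fB^\circ$.
\end{prop}

\begin{proof}
By Lemma \ref{finite}, it suffices to show that semistability passes from the closed fibre to the generic fibre of a family over a DVR. Let $v$ be a valuation on the geometric generic fibre. After a finite extension, choose a basis of $\E_m$ that is compatible with $v$ on the generic fibre, and let $D$ be its $(m,0)$-divisor. The pair $(X,\Delta+(1-\e_m)D)$ is klt on the closed fibre by Lemma \ref{basis}, hence also on the generic fibre. So $A(v)\ge(1-\e_m)S_0^m(v)$, and we let $m\to\infty$.
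\end{proof}

\section{The good moduli space}

Let $R$ be a DVR essentially of finite type, with uniformizer $\pi$. Let $\Sigma$ be one of the regular surfaces
\[ \Spec R[t],\qquad \Spec R[s,t]/(st-\pi). \]
In the first case we put $s=\pi$. The group $\Gm$ acts with weight $1$ on $t$, and with weight $-1$ on $s$ in the second case. Let $0$ be the point $s=t=0$. For a scheme $Y$ over $\Sigma$, let $Y_s$ and $Y_t$ denote the divisors $s=0$ and $t=0$.

The next proposition says that $\fM$ is $\Theta$-reductive and S-complete. The extension is automatically unique, since the diagonal is affine.

\begin{prop}\label{extend}
Every $\Gm$-equivariant family $\X^\circ\to\Sigma\setminus0$ in $\fM$ extends to an equivariant family in $\fM$ over $\Sigma$.
\end{prop}

\begin{proof}
Over $\{t\ne0\}$, the family is pulled back from a family $X\to\Spec R$. Put $Y=X\times_R\Sigma$ and $E=\X^\circ_t$. Then $E$ is a prime divisor over $Y$. If $E$ is the strict transform of $Y_t$, then the two families agree in codimension one and are anticanonically polarized, so $Y$ is the required extension. We therefore assume that $E$ is exceptional over $Y$. Put $a=A_{Y,\Delta+Y_t}(E)$.

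\emph{Step 1: $E$ is almost an lc place.}
The graded $\mathcal O_\Sigma$-module $\E_m=H^0(\X^\circ,mL)$ is reflexive, hence free. Any $T\times\Gm$-homogeneous basis has the form $t^{-b_{\alpha,i}}\sigma_{\alpha,i}$, where $\sigma$ is an $R$-basis of $H^0(X,mL)$. Let $D$ be the $(m,0)$-divisor of $\sigma$, pulled back to $Y$, and put $b(m)=\sum w_{m,\alpha}b_{\alpha,i}$. This number does not depend on the basis.

At the generic point of $E$ we have $\ord_E t=1$, and $L_{\X^\circ}$ is the pull-back of $L_Y$ minus $aE$. Hence
\begin{equation}\label{order}
\ord_E\sigma_{\alpha,i}=b_{\alpha,i}+ma,\qquad \ord_ED=a+b(m).
\end{equation}
Apply Lemma \ref{basis} to the closed fibre of $X$. By inversion of adjunction,
\begin{equation}\label{lcY}
(Y,\ \Delta+Y_s+Y_t+(1-\e_m)D)\quad\text{is lc}.
\end{equation}
So $a_m:=a-(1-\e_m)(a+b(m))\ge0$, and $\limsup b(m)\le0$.

For the second surface, exchanging $s$ and $t$ changes the signs of the $b_{\alpha,i}$, so $b(m)\to0$. For the first surface, $b(m)$ tends to $-\beta_g$ of the test configuration of the generic fibre of $X$. This is zero because its central fibre is semistable. In both cases $a_m\to0$.

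\emph{Step 2: the extension.}
For large $m$ and small $\e'>0$, the pair $(Y,\Delta+(1-\e')Y_t+(1-\e_m)D)$ is klt and log Fano over $\Sigma$, and $E$ has log discrepancy less than $1$. By \cite{BCHM}, there is a $\Q$-factorial model $Y'\to Y$ which extracts exactly $E$, and $Y'$ is of Fano type over $\Sigma$.

Let $\tilde Y_t$ be the strict transform of $Y_t$. Elements of $\E_m$ have poles of order $O(m)$ along $\tilde Y_t$, because $\bigoplus\E_m$ is finitely generated over $\Sigma\setminus0$. So, for $k\gg0$, the ring $\bigoplus\E_m$ is the section ring of $-(K_{Y'}+\Delta)+k\tilde Y_t$. By \cite{BCHM} it is finitely generated, and $Y'\dashrightarrow\X:=\mathrm{Proj}_\Sigma\bigoplus\E_m$ is a birational contraction.

The scheme $\X$ extends $\X^\circ$ equivariantly. No divisor of $Y'$ lies over $0$, so no divisor of $\X$ does. Hence $L_\X=-(K_\X+\Delta)$ is $\Q$-Cartier and relatively ample. Since $\X$ is of klt type, it is Cohen--Macaulay. Its fibres have dimension $n$, so it is flat over $\Sigma$.

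Add $\e_mH$ to \eqref{lcY}, where $H\sim_\Q L_Y$ is general. This gives an lc Calabi--Yau pair over $\Sigma$. Take its crepant transform on $\X$ and discard $H$. We find that
\begin{equation}\label{lcX}
(\X,\ \Delta+\X_s+(1-a_m)\X_t+(1-\e_m)\mathcal D)\quad\text{is lc},
\end{equation}
where $\mathcal D$ is the $(m,0)$-divisor of any homogeneous basis of $\E_m$. The model $\X$ does not depend on $m$, so $(\X,\Delta+\X_s+\X_t)$ is lc. By adjunction, $\X\to\Sigma$ is locally stable, and its fibre $(X_0,\Delta_0)$ over $0$ is slc \cite[Chapter 4]{Kol2}.

\emph{Step 3: monomial bases.}
We may replace $R$ by a finite unramified extension, so that the objects chosen below on the geometric fibre $X_0$ are defined over the residue field.

Let $u_1,\dots,u_p$ be $T\times\Gm$-homogeneous generators of a sufficiently divisible Veronese subring of $\bigoplus V_m(X_0)$. Lift them to homogeneous elements of $\bigoplus\E_m$. For each $m$, choose monomials in the $u_j$ that form a basis of $V_m(X_0)$. Their lifts form a basis of $\E_m$, whose divisor is $\mathcal D=\sum_j c_{m,j}\dv u_j$. The coefficients $c_{m,j}\ge0$ are bounded. Let $(c_j)$ be a subsequential limit. Passing to the limit in \eqref{lcX} and using adjunction, we get that
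\begin{equation}\label{lc0}
\Big(X_0,\ \Delta_0+\sum_{c_j>0}c_j\dv u_j\Big)\quad\text{is slc}.
\end{equation}

Suppose $(X_0,\Delta_0)$ is not klt. Since $X_0$ is connected, it has an lc centre $W\subsetneq X_0$; if $X_0$ is reducible, we take a component. This centre is invariant. Choose the generators so that $u_1\ne0$ vanishes on $W$. Let $l=\deg u_1$ and $k=\lfloor m/2l\rfloor$. The section $u_1$ is nonzero on some component of $X_0$, so $u_1^kV_{m-kl}(X_0)$ has dimension at least a fixed positive multiple of $N_m$. Choose our bases to contain a basis of this subspace made of monomials divisible by $u_1^k$. Then $c_1>0$, which contradicts \eqref{lc0}. So $X_0$ is log Fano.

Suppose $X_0$ is unstable. By Lemmas \ref{basis} and \ref{test}, it has a $T\times\Gm$-invariant special valuation $v$ with $A(v)<S_g(v)$. Choose the $u_j$ so that their initial forms generate the associated graded ring of $v$. Choose the monomials so that they give bases of $\gr_vV_m(X_0)$. Then $\sum c_jv(u_j)=S_g(v)>A(v)$, which again contradicts \eqref{lc0}.
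\end{proof}

\begin{thm}\label{good}
The stack $\fM$ has a separated good moduli space $\M=\M_{\chi,g}$. Its closed points correspond to the $g$-K-polystable pairs.
\end{thm}

\begin{proof}
The first claim follows from Propositions \ref{open} and \ref{extend} and (K6).

For the first surface, the proof of Proposition \ref{extend} uses the semistability of the fibres over $\{t=0\}$ only to get $\beta_g=0$. Apply that proof to a constant family of test configurations. It shows that a special test configuration of a semistable pair with $\beta_g=0$ has semistable central fibre. So such test configurations are exactly the maps $[\mathbb A^1/\Gm]\to\fM$.

If $X$ is a closed point of $\fM$, every such map with general point $X$ factors through the residual gerbe of $X$, and hence is a product. If $X$ is not closed, it degenerates to a closed point by such a map \cite{AHLH}, and this map is not a product.
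\end{proof}

\section{Canonical projective structure}

\subsection{Reduction to ordinary K-stability}

We call a semistable $T$-pair $X$ \emph{saturated} if the following holds: for every special test configuration with semistable central fibre $X_0$, the groups $T$ and $T\times\Gm$ have the same image in $\mathrm{Aut}(X_0)$.

If $X$ is not saturated, we can replace $(X,T)$ by $(X_0,T\times\Gm)$ and pull back $g$, using Lemma \ref{basis}. This does not change the image of the pair in $\M$, and it increases $\dim P\le n$. So \emph{every geometric point of $\M$ is represented by a pair that is saturated for some torus $T'\supset T$.}

\begin{lem}\label{key}
Let $X$ be saturated.
\begin{enumerate}
\item For all large $m$ and all $(m,\theta)$-divisors $D$, the pair $(X,\Delta+D)$ is a K-semistable log Fano pair.
\item There is a rational $\e\in(0,1)$ such that
\[ A(v)\ge(1-\e)S_g(v)+\e\,v(\Gamma) \]
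for every valuation $v$ and every divisor $\Gamma=k^{-1}\dv(u)$ with $0\ne u\in V_{k,0}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\e\ge0$ be rational and small, and let $m$ be large, both independently of $\Gamma$. We show that
\[ B_D=\Delta+(1-\e)D+\e\Gamma \]
is a K-semistable boundary for all $(m,\theta)$-divisors $D$. The case $\e=0$ is (1). For $\e>0$, the claim gives $A(v)\ge(1-\e)S^m_\theta(v)+\e v(\Gamma)$, and (2) follows as $m\to\infty$.

We have $-(K_X+B_D)\sim_\Q(1-\e)\theta L$. By \eqref{approx} and (K1),
\[ A_{X,B_D}(v)\ge\big(\theta-(n+1)(\e+\e_m)\big)S(v). \]
So these pairs are log Fano, and $\rho:=\inf_D\delta(X,B_D)$ is at least $1-(n+1)(\e+\e_m)/\theta$. Take $\e$ small and $m\ge m_0$ large, so that this bound forces $(1-\e)\rho>\max(1-\gamma,1/2)$. Here $\gamma$ and $m_0$ come from Lemma \ref{finite}.

Suppose $\rho<1$. By (K3), some $D$ attains the infimum. Let $v$ be an invariant valuation computing $\delta(X,B_D)$, and let $X_0$ be its central fibre. If $D'$ comes from a basis compatible with $v$, then $v(D')\ge v(D)$. By minimality, $v$ also computes $\delta(X,B_{D'})=\rho$. Every $T\times\Gm$-homogeneous basis of $V_m(X_0)$ consists of the initial forms of such a basis. So (K2) gives
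\[ \delta(X_0,\Delta_0+(1-\e)D_0+\e\Gamma_0)=\rho \]
for the divisor $D_0$ of every such homogeneous basis.

Let $v'$ be a $T$-invariant valuation on $X_0$. Choose a basis compatible with $v'$ and with the weight filtration of $\Gm$. Its divisor $D''$ degenerates under $\Gm$ to some $D_0$ as above, and $\Gamma_0$ is $\Gm$-invariant. By lower semicontinuity, $\delta(X_0,\Delta_0+(1-\e)D''+\e\Gamma_0)\ge\rho$. Hence
\[ A_{X_0,\Delta_0}(v')\ge(1-\e)\big(v'(D'')+\rho\theta S(v')\big)\ge(1-\e)\rho\,S^m_\theta(v'). \]
It follows that $X_0\in\fB^\circ$, and Lemma \ref{finite} shows that $X_0$ is semistable.

Since $X$ is saturated, $\Gm$ acts on $X_0$ through some $\zeta\in\mathsf N_\Q$. This means that $v(u)=\langle\alpha,\zeta\rangle+kA(v)$ for all nonzero $u\in V_{k,\alpha}$. Thus $v(\Gamma)=A(v)$, and \eqref{balance} gives $v(D)+\theta S(v)=A(v)$. So $A_{X,B_D}(v)=(1-\e)\theta S(v)$, that is, $\rho=1$. This is a contradiction.
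\end{proof}

\subsection{Properness}

Let $R$ be the local ring of a smooth curve at a closed point, with uniformizer $\pi$ and fraction field $K$. Fix an extension $\val$ of its valuation to $\bar K$, with $\val\pi=1$ and valuation ring $\bar R$. We freely replace $R$ by the corresponding DVR in a finite extension of $K$, and we keep the normalization of $\val$.

A \emph{model} of a log Fano pair $(X_K,B)$ is a normal flat projective $R$-scheme $\X$ with generic fibre $X_K$ and integral closed fibre, such that $-(K_\X+B)$ is ample. Here $B$ also denotes its closure. A model defines lattices $\V_m=H^0(\X,-m(K_\X+B))$.

Fix a reference model with lattices $\V_m^0$. Define $\deg\V_m$ by $\det\V_m=\pi^{-\deg\V_m}\det\V^0_m$, and put
\[ \hgt(\X)=-\lim_{m\to\infty}\frac{\deg\V_m}{mN_m}. \]
Up to a positive factor, this is the degree of the CM lattice of $\X$ relative to that of the reference model.

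\begin{lem}\label{models}
Let $(X_K,B)$ be a K-semistable log Fano $T$-pair. After a finite extension, it has a $T$-equivariant model with K-semistable closed fibre. Every model with K-semistable closed fibre minimizes $\hgt$ among all models.
\end{lem}

\begin{proof}
By (K4) and (K6), there is a model with K-semistable closed fibre. Choose $k$ such that $-k(K+B)$ is very ample on all K-semistable pairs with the given invariants. Choose $\eta\in\mathsf N$ separating the $T$-weights in degree $k$. By $\Theta$-reductivity, the product test configuration of $X_K$ given by $\eta$ extends over $R$. Its restriction to $t=0$ is an $\eta$-equivariant model with K-semistable closed fibre. The lattice $\V_k$ of this model is $\eta$-stable, hence $T$-stable. The model is the closure of $X_K$ in $\mathbb P(\V_k)$, so it is $T$-equivariant.

Now let $\X$ have K-semistable closed fibre $X_0$, and let $\X'$ be any model, with closed fibre $E$. Put $a=A_{\X,B+X_0}(E)$. Choose a basis $\sigma_i$ of $\V_m$ such that $\pi^{-b_i}\sigma_i$ is a basis of $\V'_m$. As in \eqref{order}, we have $\ord_E\sigma_i=b_i+ma$. Apply Lemma \ref{basis} with the trivial torus, and use inversion of adjunction. This gives
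\[ (1-\e_m)\Big(a+\frac{\sum b_i}{mN_m}\Big)\le a. \]
Since $\sum b_i=\deg\V_m'-\deg\V_m$, we get $\hgt(\X')\ge\hgt(\X)$.
\end{proof}

\begin{prop}\label{proper}
The space $\M$ is proper.
\end{prop}

\begin{proof}
It suffices to extend a map $\Spec K\to\M$ over $R$, after a finite extension. We enlarge the torus and represent this point by a pair $X_K$ that is saturated over $\bar K$. We keep the notation $T$, $\fB$, $\fM$ for the enlarged data. Our task is to find an equivariant model with semistable closed fibre.

Fix $m\ge m_0$ so large that Lemma \ref{key}(1) holds. For a basis $\sigma$ of $V_m(X_{\bar K})$, Lemma \ref{models} gives an equivariant model $\X_\sigma$ of $(X_K,\Delta+D_\sigma)$ with K-semistable closed fibre. As $D_\sigma\sim_\Q(1-\theta)L$, it is also a model of $(X_K,\Delta)$, and its closed fibre has $\delta\ge\theta$. We take one of these as the reference model of $(X_K,\Delta)$.

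Let $\mathbf G\cong\prod_\alpha GL(N_{m,\alpha})_R$ be the scheme of bases of the lattices $\V^0_{m,\alpha}$. For an equivariant model $\X$ of $(X_K,\Delta)$ with closed fibre in $\fB$, put
\[ \hgt^m(\X)=\theta\hgt(\X)-\sum_\alpha w_{m,\alpha}\deg\V_{m,\alpha}. \]

\emph{Step 1: comparison with pairs.}
Let $\ord_\X(u)$ be the largest $c$ with $u\in\pi^c\V_m$. For $\sigma\in\mathbf G(R)$, put $o=\sum w_{m,\alpha}\ord_\X(\sigma_{\alpha,i})$. The sections $\sigma$ identify $-(K_\X+\Delta+D_\sigma)$ with $\theta L+o\dv(\pi)$. So $\X$ is a model of $(X_K,\Delta+D_\sigma)$. Measured against the lattices $\V^0_{k\theta}$, its height as such a model is
\[ \Phi(\X,\sigma)=\theta\hgt(\X)-\sum_{\alpha,i}w_{m,\alpha}\ord_\X(\sigma_{\alpha,i}). \]
We have $\sum_i\ord_\X(\sigma_{\alpha,i})\le\deg\V_{m,\alpha}$, with equality when $\sigma$ diagonalizes the two lattices. Therefore
\begin{equation}\label{minphi}
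\hgt^m(\X)=\min_{\sigma\in\mathbf G(\bar R)}\Phi(\X,\sigma).
\end{equation}
By Lemma \ref{models}, $h(\sigma):=\Phi(\X_\sigma,\sigma)$ is the minimum of $\Phi(\,\cdot\,,\sigma)$ over all models.

\emph{Step 2: $h$ attains its minimum on $\mathbf G(\bar R)$.}
The pairs $(X_K,\Delta+D_\sigma)$ define a morphism from $\mathbf G_K$ to an ordinary K-moduli space. The identification in Step 1 and the reference model trivialize the pull-back of the CM line bundle. By (K4), a power of that line bundle is generated by sections. These pull back to regular functions $f_j$ on $\mathbf G_K$ with no common zero.

The values $f_j(\sigma)$ generate the corresponding power of the CM lattice of $\X_\sigma$. Hence there is a constant $c>0$ with
\[ \min_j\val f_j(\sigma)=-c\,h(\sigma). \]
Multiply all $f_j$ by one power of $\pi$, so that they generate an ideal $I\subset\mathcal O_{\mathbf G}$. This ideal contains a power of $\pi$, and we must maximize $\val(\sigma^*I)$.

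On the normalized blow-up of $I$, let $F_i$ be the components of the closed fibre. Write $I=\mathcal O(-\sum a_iF_i)$ and $\dv\pi=\sum b_iF_i$. Then $\val(\sigma^*I)\le\max_i a_i/b_i$. Equality holds when the lift of $\sigma$ passes through a general point of a component attaining the maximum. Such a $\sigma$ exists after a finite extension.

\emph{Step 3: the minimizer is semistable.}
Let $\sigma$ minimize $h$, and put $\X=\X_\sigma$. Let $\X'$ be any equivariant model with closed fibre in $\fB$, and let $\sigma'$ attain \eqref{minphi} for $\X'$. Then
\[ \hgt^m(\X')=\Phi(\X',\sigma')\ge h(\sigma')\ge h(\sigma)\ge\hgt^m(\X). \]
So $\X$ minimizes $\hgt^m$.

Suppose its closed fibre $X_0\in\fB^\circ$ is unstable. Take $v$ as in Lemma \ref{finite}, given by a point $z_0\in Z$ and a cocharacter $\eta$. Lift $z_0$ to a point $z\in Z(R)$ representing $\X$. For $k\gg0$, the point $\eta(\pi^{1/k})z$ extends to a model $\X'$ whose closed point is $\lim\eta(t)z_0\in Z$. To see this, lift to an invariant affine chart of the normalization of $Z$ containing the limit. The coordinates of negative weight vanish at $z_0$, so their values on $z$ have positive valuation.

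Near the limit point, each line bundle $\det\E_{l,\alpha}$ has an $\eta$-semi-invariant generator. Hence passing from $\X$ to $\X'$ adds to $\deg\V_{l,\alpha}$ the total weight on $\gr_vV_{l,\alpha}(X_0)$, divided by $k$. Consequently
\[ \hgt^m(\X')-\hgt^m(\X)=\tfrac1k\big(A(v)-S^m_\theta(v)\big)<0. \]
This contradicts the minimality of $\X$.
\end{proof}

\subsection{The weighted CM line bundle}

Let $\Pi\subset\mathrm{Pic}(\fM)$ be the subgroup generated by the line bundles $\det\E_{m,\alpha}$. It is finitely generated. Indeed, for large $m$ the Koszul complex of $f^*\E_r\to\mathcal O(rL)$ gives
\[ \sum_i(-1)^i\,[\wedge^i\E_r\otimes\E_{m-ir}]=0 \]
in $T$-equivariant K-theory. This expresses $\det\E_{m,\alpha}$ through determinants of lower degree. In the finite dimensional space $\Pi_\R$, put
\[ \lambda_m=-\frac1{mN_m}\sum_\alpha g(\alpha/m)\det\E_{m,\alpha}. \]

Consider a family $f:\X\to C$ in $\fM$ over a smooth projective curve, and two points $b\ne p$ of $C$. Filter $V_m=\E_m|_b$ by
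\begin{equation}\label{filt}
\F^aV_m=\mathrm{Im}\big(H^0(C,\E_m(-\lceil a\rceil p))\to V_m\big).
\end{equation}
This filtration is invariant, multiplicative and linearly bounded. A bundle with negative slopes has no sections, and a bundle with slopes at least twice the genus is globally generated. So the jumping numbers of $\F$ on $V_{m,\alpha}$ differ from the Harder--Narasimhan slopes of $\E_{m,\alpha}$ by a constant depending only on the genus. Hence $\deg_C\lambda_m\to-S_g(\F)$.

By \eqref{futaki}, the weight of $\lambda_m$ under a one parameter subgroup of a stabilizer tends to $0$.

These degrees and weights span a space of linear forms on $\Pi_\R$, and the limit is a linear function on that space. So there is a $\lambda_g\in\Pi_\R$ with degree $-S_g(\F)$ on every such curve and with all weights zero. The weights are integral on $\Pi$, so $\lambda_g$ is a real combination of line bundles with all weights zero.

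The stabilizers of closed points are reductive and have boundedly many components. They therefore act trivially on a power of each of these line bundles, and that power descends to $\M$ \cite[Theorem 10.3]{Alp}. Thus $\lambda_g$ descends to an $\R$-line bundle $\Lambda$ on $\M$, the \emph{weighted CM line bundle}. It is unique up to numerical equivalence.

\subsection{Projectivity}

\begin{thm}\label{main}
The $\R$-line bundle $\Lambda$ is ample, and $\M$ is a projective scheme.
\end{thm}

\begin{proof}
Let $W\subset\M$ be an integral closed subspace of dimension $\nu>0$. Represent its geometric generic point by a saturated pair, and spread this pair out. We get a smooth projective variety $B$, a generically finite surjection $B\to W$, and a family over an open set $B^\circ\subset B$ with saturated geometric generic fibre. We again write $T$ for the enlarged torus. Enlarging the torus does not change the degree of $\Lambda$ on curves.

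Take a transcendence basis $\phi_1,\dots,\phi_\nu$ of $\C(W)$. After blowing up, it defines a generically finite morphism $B\to(\mathbb P^1)^\nu$. Let $H$ be the pull-back of $\mathcal O(1,\dots,1)$, which is nef and big.

Fix a very general point $b\in B^\circ$. The fibre $X_b$ is isomorphic to the geometric generic fibre, compatibly with $T$, over an isomorphism of ground fields. So $X_b$ is saturated. Let $\e$ be given by Lemma \ref{key}(2) for $X_b$. We claim that there is a constant $c$ such that
\begin{equation}\label{curve}
H\cdot C\le c\,\max(\Lambda\cdot C,0)
\end{equation}
for every smooth projective curve $C\to B$ through $b$.

Put $d=\Lambda\cdot C$, and fix a rational $e>\max(d,0)$. We may pass to finite covers of $C$, multiplying $d$ and $e$ by the degree. So we may assume that $e$ is an integer. By Proposition \ref{proper} for the enlarged torus and (K6), we may also assume that the family extends to a semistable family $f:\X\to C$. Write $L=-(K_{\X/C}+\Delta)$ and $F=f^{-1}(p)$, and let $\F$ be the filtration \eqref{filt}. Below, $O(e)$ denotes a quantity bounded by $e$ times a constant independent of $C$ and $e$. We must show that $H\cdot C=O(e)$.

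\emph{Step 1: if $\F^{ka}V_{k,0}\ne0$ with $ka\in\mathbb Z$, then $\e a\le(1-\e)d$.}
A nonzero element of this space extends to a divisor $\Gamma\sim_\Q L-aF$ on $\X$. A basis compatible with $\F$ gives a divisor $D_m\sim_\Q L-a_mF$ which restricts to an $(m,0)$-divisor on $X_b$, and $a_m\to S_g(\F)=-d$. Take $a'$ with $L+a'F$ ample, and a general $H'\sim_\Q L+a'F$. Put
\[ \Theta_m=(1-\e_m)\big((1-\e)D_m+\e\Gamma\big)+2\e_mH'. \]
By Lemma \ref{key}(2) and \eqref{approx}, the pair $(\X,\Delta+\Theta_m)$ has a klt fibre over $b$. The divisor $K_{\X/C}+\Delta+\Theta_m$ is $f$-ample, so it is nef by (K5). Its limit $((1-\e)d-\e a)F$ is therefore nef.

\emph{Step 2: an upper bound for slopes, after twisting.}
Consider the points $(\alpha/m,a/m)$ with $a\in\mathbb Z$ and $\F^aV_{m,\alpha}\ne0$. They form a set that is closed under rational convex combinations. By Step 1, its convex hull has height at most $(1-\e)d/\e<e/\e$ over $0\in P$. The point $0$ lies in the relative interior of $P$. A supporting hyperplane, slightly perturbed, gives $\zeta\in\mathsf N_\Q$ with
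\[ a+\langle\alpha,\zeta\rangle\le me/\e \]
for all these points.

Symmetric powers of semistable bundles are semistable, and the section ring of a fibre is a domain. Hence $\mu_{\max}(\E_{km,k\alpha})\ge k\mu_{\max}(\E_{m,\alpha})$, where $\mu_{\max}$ is the largest slope. Letting $k\to\infty$, we obtain
\[ \mu_{\max}(\E_{m,\alpha})+\langle\alpha,\zeta\rangle\le me/\e . \]

After a finite cover, $\zeta$ is integral. Twist the family by the $T$-torsor induced from $\mathcal O_C(p)$ by $\zeta$, so that $\E_{m,\alpha}$ becomes $\E_{m,\alpha}(\langle\alpha,\zeta\rangle p)$. The new family is Zariski locally isomorphic to the old one, and it has the same $d$ by \eqref{bary}. We work with it from now on. Thus $\mu_{\max}(\E_m)\le me/\e$ for all $m$.

\emph{Step 3: a lower bound for slopes.}
The jumping numbers of $\F$ on $V_m$, divided by $m$, are at most $e/\e$. Their $g$-weighted mean tends to $-d\ge-e$. For an integer $c_1>0$, put $U_m=\F^{-c_1em}V_m$. Markov's inequality gives
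\[ \liminf_m\frac{\dim U_m}{N_m}\ge1-\kappa,\qquad \kappa=\frac{1+1/\e}{\theta(c_1+1/\e)} . \]

Let $E$ be any divisor over $X_b$, and put $y=\inf_m\ord_E(U_m)/m$. Then
\[ 1-\kappa\le\frac{\vol(L-yE)}{\vol(L)}\le1-\Big(\frac y{\tau(E)}\Big)^n \]
on $X_b$. For the second inequality, take an Okounkov body whose first coordinate is $\ord_E$. This coordinate ranges over $[0,\tau(E)]$. Shrink the body by the factor $y/\tau(E)$ towards a point where the coordinate is $0$.

By (K1) and $\delta(X_b)\ge\theta$, we get $y\le\kappa^{1/n}(n+1)A(E)/\theta$. Fix $c_1$, depending only on $n,\theta,\e$, so that $y\le A(E)/3$ for all $E$. Then the graded sequence of base ideals of the $U_m$ has log canonical threshold at least $3$ (see \cite{BJ}). So, for large $m$, a general $\Theta_b\in\frac1m|U_m|$ makes $(X_b,\Delta_b+2\Theta_b)$ klt.

Extend $\Theta_b$ to $\Theta\sim_\Q L+c_1eF$ on $\X$. By (K5), the divisor $K_{\X/C}+\Delta+2\Theta\sim_\Q L+2c_1eF$ is nef. The second part of (K5) then shows that $\E_m(2(m+1)c_1e\,p)$ is nef for every $m$. Together with Step 2, this proves that for each fixed $m$ all slopes of $\E_m$ are $O(e)$.

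By Riemann--Roch, $\deg\E_m$ is a polynomial in $m$:
\[ \deg\E_m=\frac{L^{n+1}}{(n+1)!}\,m^{n+1}-\frac{K_{\X/C}\cdot L^n}{2\,n!}\,m^n+\cdots. \]
Its values at $n+2$ fixed degrees are $O(e)$, so all its coefficients are $O(e)$. Hence $L^{n+1}$ and $\Delta\cdot L^n=-L^{n+1}-K_{\X/C}\cdot L^n$ are $O(e)$.

\emph{Step 4: the degrees of the $\phi_j$.}
The tensor product of the Chow forms of $X$ and $q\Delta$ in $\mathbb P(V_r)$ is a line in a representation $\mathsf W$ of $G$. The dual $\mathsf W^\vee$ is a direct summand of a tensor power of $V_r$. Let $Y$ be the closure of the set of these lines, taken over all fibres over $B^\circ$ and all bases.

The Chow point determines the embedded $T$-pair, and hence its image in $\M$. So each $\phi=\phi_j$ is a $G$-invariant rational function on $Y$. Write $\phi=Q_1/Q_2$ with $Q_1,Q_2\in\Sym^k\mathsf W^\vee$. As $b$ is general, $Q_2$ is nonzero at a Chow point of $X_b$. The space
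\[ \mathsf U=\{(Q_1',Q_2')\in(\Sym^k\mathsf W^\vee)^{\oplus2}\mid Q_1'=\phi\,Q_2'\text{ on }Y\} \]
is a subrepresentation. It is a direct summand, since $G$ is reductive. By Step 3, all slopes of the associated bundle $\mathcal U$ on $C$ are $O(e)$.

The Chow points of the fibres of $f$ define a line bundle $\mathcal C$, a quotient of the bundle associated with $\mathsf W^\vee$. Its degree is
\[ \deg\mathcal C=(rL)^{n+1}+q\Delta\cdot(rL)^n=O(e). \]
Evaluation gives a map $\mathcal U\to\mathcal C^k\oplus\mathcal C^k$. Its image is a line bundle $\mathcal Q$, and the ratio of the two components is $\phi|_C$. Hence
\[ \deg(\phi|_C)\le k\deg\mathcal C-\deg\mathcal Q\le k\deg\mathcal C-\mu_{\min}(\mathcal U)=O(e). \]
Summing over $j$ and letting $e$ decrease to $\max(d,0)$ proves \eqref{curve}.

\emph{Conclusion.}
For $\nu=1$, the inequality \eqref{curve} with $C=B$ gives $\Lambda\cdot W>0$. So $\Lambda$ is nef.

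For general $\nu$, apply \eqref{curve} to complete intersections of sufficiently ample divisors through $b$. By continuity, $(c\Lambda-H)\cdot H_1\cdots H_{\nu-1}\ge0$ for all nef classes $H_i$ on $B$. Therefore
\[ 0<H^\nu\le c\,\Lambda\cdot H^{\nu-1}\le\dots\le c^\nu\Lambda^\nu . \]
The theorem now follows from (K7).
\end{proof}

\subsection{Consistency}

Following \cite{Ino}, call $(T,\chi)$ \emph{K-optimal} if the action is effective and the unique $\xi\in\mathsf N_\R$ with $\int x\,e^{\langle x,\xi\rangle}d\mu=0$ lies in no proper rational subspace. For such a character, take $g$ proportional to $e^{\langle x,\xi\rangle}$. We use three further known results.

\begin{enumerate}
\item[(S1)] A log Fano $T$-pair is $g$-K-polystable if and only if it has a K\"ahler--Ricci soliton with vector field $\xi$ \cite{BW, HL1}, \cite[Theorem 1.3]{BLXZ1}. The soliton and its vector field are unique up to automorphisms \cite{BW}.

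\item[(S2)] A Fano $T$-manifold is called \emph{gentle} if it has an equivariant isotrivial degeneration to a smooth $g$-K-polystable one. The complex space $\KR(n)$ is a finite disjoint union of spaces $\mathcal K_{T,\chi}$, indexed by K-optimal characters. Each $\mathcal K_{T,\chi}$ is universal for maps from the analytic stack of gentle Fano $T$-manifolds with character $\chi$ to complex spaces \cite[Theorem 4.8, Proposition 4.11]{Ino}.

\item[(S3)] The space $\overline{\KR}(n)$ is compact and metrizable, and its points are $\Q$-Fano varieties with solitons. There is a $k$ with the following property. If $X_i\in\KR(n)$ converge to $X_\infty$, then their embeddings by orthonormal bases of $H^0(-kK_{X_i})$ subconverge in the Hilbert scheme to an embedding of $X_\infty$ by $-kK_{X_\infty}$, and the soliton vector fields converge as well \cite[Theorem 1.2, Section 6]{PSS}, \cite[Section 4.3]{Ino}.
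\end{enumerate}

\begin{thm}\label{soliton}
Let $(T,\chi)$ be K-optimal.
\begin{enumerate}
\item The closed points of the projective scheme $\M_{\chi,g}$ are the isomorphism classes of log Fano pairs with K\"ahler--Ricci solitons that have $q\Delta$ integral and K-optimal character $(T,\chi)$.
\item For $q=1$, the points represented by smooth polystable varieties form a Zariski open subset $\M^{\rm sm}_\chi$, and $\mathcal K_{T,\chi}\cong(\M_\chi^{\rm sm})^{\rm an}$. The stack of gentle manifolds is the analytification of the preimage of $\M_\chi^{\rm sm}$ in $\fM_{\chi,g}$.
\item The space $\overline{\KR}(n)$ is homeomorphic to the finite disjoint union of the Zariski closures of the $\M_\chi^{\rm sm}$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) This follows from the Main Theorem and (S1). An automorphism of $T$ preserving $\chi$ fixes $\xi$, and hence is trivial. So no further identification of points occurs.

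(2) The singular members form a closed substack of $\fM$, and its image in $\M$ is closed. A point lies outside this image exactly when its polystable representative is smooth. So $\M^{\rm sm}_\chi$ is open.

Let $[Z^{\rm sm}/G]$ be its preimage. Each member degenerates by a special test configuration to its smooth polystable representative, so it is gentle. Conversely, a gentle manifold lies in this preimage, since the preimage is open.

An analytic family of Fano $T$-manifolds with bases of the $\E_{r,\alpha}$ is the same as a holomorphic map to the analytified scheme of such framed manifolds \cite[Proposition 4.3]{Ino}. Hence the stack of gentle manifolds is $[(Z^{\rm sm})^{\rm an}/G^{\rm an}]$. The analytification of the good quotient $Z^{\rm sm}\to\M^{\rm sm}_\chi$ is a categorical quotient of complex spaces \cite{Snow}. So $(\M^{\rm sm}_\chi)^{\rm an}$ has the universal property in (S2).

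(3) Let $X_i\to X_\infty$ be as in (S3). After passing to a subsequence, the $X_i$ have the same character $(T,\chi)$. Choose the orthonormal bases to consist of eigenvectors. Then $X_\infty$ is $T$-invariant, with character $\chi$ and soliton vector field $\xi$. By (S1), it defines a point of $\M_{\chi,g}$. We obtain a map $\Psi$ from $\overline{\KR}(n)$ to the disjoint union of the $\M_{\chi,g}$. It is injective by the uniqueness in (S1).

We show that $\Psi(X_i)\to\Psi(X_\infty)$. In the $T$-fixed Hilbert scheme, take the closure of the locus of Fano manifolds embedded by $-kK$. Let $U$ be its open subset parametrizing normal varieties, and let $\tilde U\to U$ be a resolution. The family over $\tilde U$ has normal total space and integral fibres. The divisor class $kK+\mathcal O(1)$ is trivial on the generic fibres, so it is pulled back from $\tilde U$. Hence the family is $\Q$-Gorenstein.

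The locus in $\tilde U$ of klt semistable fibres is open and maps to $\M_{\chi,g}$. Since $\tilde U\to U$ is proper, lifts of the points $[X_i]$ subconverge to a point over $[X_\infty]$, which lies in this locus. The argument applies to every subsequence, so $\Psi(X_i)\to\Psi(X_\infty)$.

As $\KR(n)$ is dense, a diagonal argument shows that $\Psi$ is continuous. Its source is compact and its target is Hausdorff, so $\Psi$ is a homeomorphism onto the closure of $\bigsqcup\M^{\rm sm}_\chi$. This closure is the Zariski closure.
\end{proof}

\section{Discussions}

\subsection{On some special cases}

Theorem \ref{soliton}(2) shows that gentle Fano $T$-manifolds with a K-optimal character are semistable. It also shows that Inoue's moduli space is the analytification of a good moduli space. Both properties were anticipated in \cite{Ino}.

For singular varieties, one cannot drop the condition that $\chi$ be fixed. Toric del Pezzo surfaces all carry solitons, and they form an unbounded family (see \cite{PSS}).

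No convexity of $g$ was used. The Main Theorem therefore applies to all the weighted solitons of \cite{HL1}. This includes Mabuchi solitons, for which $g$ is affine.

\subsection{Future studies}

The K-stability of a Fano cone can be expressed as weighted K-stability of a quasi-regular quotient, with weight $\ell^{-n-2}$ for an affine function $\ell$. The Main Theorem covers these weights. We have not compared the two moduli functors, so we do not claim Odaka's projectivity conjecture \cite{Oda} here.

\begin{quest}
Is each component of the moduli space of Fano cones finite over some $\M_{\chi,g}$, including its non-reduced structure?
\end{quest}

\begin{quest}
In the soliton case, is $\Lambda$ represented by a Weil--Petersson current with continuous local potentials?
\end{quest}

\end{document}
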